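# Two-dimensional sandpile avalanches: a tail bound beyond all powers of the logarithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** Add one grain to the stationary Abelian sandpile on $\mathbb Z^2$. We prove that the avalanche reaches distance $r$ with probability at most $C\exp(-c\sqrt{\log r})$. The same bound holds for the number of topplings, also uniformly in finite boxes. The best previous bound was $C(\log r)^{-a}$ for some $a>0$. The proof constructs a statistic that detects the size of a toppling wave and is almost conserved from one wave to the next.

## 1. Introduction

In the sandpile model of Bak, Tang and Wiesenfeld [BTW] on a finite set $\Lambda\subset\mathbb Z^2$, a site with at least four grains topples by sending one grain to each neighbour. Grains leaving $\Lambda$ are lost. Under repeated addition and stabilization, the stationary law $\nu_\Lambda$ is uniform on the recurrent configurations [D]. It has a weak limit $\nu$ as $\Lambda\uparrow\mathbb Z^2$ [AJ].

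Add a grain at the origin $o$. Let $\mathrm{Rad}$ be the supremum of the sup-norms of the toppled sites, and let $\mathrm{Top}$ be the total number of topplings.

**Previous results.** Avalanches are finite in dimensions $d\ge3$ [JR], and have mean-field exponents for $d\ge5$ [H]. Finiteness on $\mathbb Z^2$ is the first part of Open question 2 in Járai's paper [J]. Bhupatiraju, Hanson and Járai [BHJ] proved $\nu(\mathrm{Rad}>r)\ge r^{-3/4+o(1)}$, and gave upper bounds for avalanches with boundedly many waves. Bou-Rabee [BR] recently proved finiteness, with
$$\nu(\mathrm{Rad}>r)\le C(\log r)^{-a}\qquad\text{for some }a>0.$$
To our knowledge this is the best upper bound so far. We prove decay faster than every power of $\log r$.

**Theorem 1.** There are $c,C>0$ such that for all $r\ge2$,
$$\nu(\mathrm{Rad}>r)\le Ce^{-c\sqrt{\log r}}.$$
The same bound holds for $\nu_\Lambda$, for every finite $\Lambda\supset[-r,r]^2\cap\mathbb Z^2$.

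**Corollary 2.** For $t\ge2$, $\nu(\mathrm{Top}>t)\le Ce^{-c\sqrt{\log t}}$. The same bound holds, uniformly in $L$, when a grain is added at a uniform site of the stationary sandpile on $[-L,L]^2$. In that setting, the probability that any sand is lost is at most $Ce^{-c\sqrt{\log L}}$.

We do not prove the power law predicted in the physics literature [BTW, PKI], and we do not know whether Theorem 1 is sharp.

**Method.** An avalanche is a sequence of waves, each encoded by a spanning forest with two trees [IKP]. The argument of [BR] shows that a wave is rarely followed by a much smaller one, with a logarithmic gain. We control long sequences of waves instead, in three steps.

1. A ten-site height pattern, the *diode*, acts in the burning algorithm exactly like a directed edge. Its probability at $x$ shifts by order $1/|x|$ according to whether $x$ is deep inside or far outside the wave. A weighted count of diodes therefore detects the size of the wave.
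2. The changes that one wave makes to different diode indicators are exactly uncorrelated. So the count hardly changes during a wave.
3. The count is too noisy to use directly. We subtract the noise carried by regions, called *pockets*, of diameter $e^{-\Theta(m)}|x|$. What remains has variance $O(m)$ per scale and changes by $e^{-cm}$ per wave.

Over $n\asymp\log r$ scales, the resulting test errs with probability $e^{-cn/m}$. We take $m=\sqrt n$.

**Notation and standard facts.** We write $|x|$ for the sup-norm and $\|x\|$ for the Euclidean norm. Put $B(z,\rho)=\{x\in\mathbb Z^2:|x-z|\le\rho\}$. The *circle* of radius $\rho$ about $z$ is $\{|x-z|=\rho\}$. The set $A^+$ consists of the points within distance 5 of $A$. The Dirichlet energy is $\mathcal E$.

We use the matrix-tree theorem and the following facts about uniform spanning trees [BLPS, LP]. They are generated by Wilson's algorithm. Conditioning on edges gives the uniform tree of a minor. The probability of an edge is its effective resistance. Identifying vertices makes the tree stochastically smaller on the remaining edges.

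The potential kernel $a$ satisfies $4a(x)-\sum_{y\sim x}a(y)=-\mathbf 1_{x=o}$, $a(o)=0$, $a(e_1)=1/4$, and
$$a(x)=\tfrac1{2\pi}\log\|x\|+\text{const}+O(|x|^{-2}).$$
We also use the interior gradient estimate for discrete harmonic functions [LL].

## 2. Burning, forests and waves

A *network* $H$ is a finite directed multigraph with one or two roots, from which every vertex can be reached. An undirected edge counts as two opposite arcs. We call $H$ *regular on* $A\subset\mathbb Z^2$ if it is undirected and each point of $A$ is a non-root vertex carrying exactly its four lattice edges.

A *forest* is a choice of one incoming arc at each non-root vertex, with no cycles. We write $D(A)$ for the set of descendants of $A$, including $A$. The number of forests is $\det\Delta$, where
$$\Delta h(u)=\sum_{v\to u}(h(u)-h(v))$$
acts on functions vanishing at the roots. Put $G=\Delta^{-1}$. If $H$ is undirected, its uniform forest is the uniform spanning tree of $H$ with the roots identified.

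Let $\xi$ assign a nonnegative integer to each non-root vertex. Initially the roots are burnt. A vertex $v$ may burn once more than $\xi(v)$ arcs lead to it from burnt vertices. Let $\Omega(H)$ be the set of $\xi$ for which everything burns. We give it the uniform law.

### Explorations

Fix a total order on the arcs. An arc is *available* if it is untested, its tail is burnt and its head is not. We test available arcs one at a time. A vertex $v$ burns when the $(\xi(v)+1)$-th arc into it is tested, and that arc joins the forest.

With one root, always test the first available arc, and call the resulting forest $\Phi\xi$. With two roots $o,s$, test the first available arc with tail in the tree of $o$ as long as there is one, and afterwards the first available arc. This defines $\Phi_o\xi$. Define $\Phi_s\xi$ symmetrically.

Each map is a bijection from $\Omega(H)$ to the forests, as in [MD2, CL, CP]. To invert it, run the same procedure, burn $v$ when its forest arc is tested, and let $\xi(v)$ count the other tested arcs into $v$.

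**Lemma 2.1.** Let $P$ be the vertex set of a subtree of the forest. Which arcs inside $P$ are tested depends only on this oriented subtree, and is the same for $\Phi,\Phi_o,\Phi_s$. In particular, the oriented subtree determines $\xi(v)$ whenever $P$ contains $v$ and its neighbours.

*Proof.* No arc inside $P$ is available before the top vertex of $P$ burns. After that, the availability of these arcs depends only on which of them have been tested. Whenever one is tested, it is the first available one among them. ∎

For any network with roots $o,s$, define the permutation
$$T=\Phi_s^{-1}\Phi_o$$
of $\Omega(H)$. Let $F=F(\xi)$ be the set burnt by a fire started from $o$ alone. It is the tree of $o$ in $\Phi_o\xi$. The exploration $\Phi_o$ tests all arcs from $F$ to non-root vertices outside $F$, and none in the other direction. On the same forest, $\Phi_s$ does the opposite. By Lemma 2.1,
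$$T\xi(u)=\xi(u)+\sum_{v\to u}\bigl(\mathbf 1_F(u)-\mathbf 1_F(v)\bigr).\tag{2.1}$$

### Waves

Let $H_L$ be $B(o,L)$ with its exterior wired to a root $s$. Let $H_L'$ be the same graph with roots $o$ and $s$, and write $\mathbb P',\mathbb E'$ for its uniform law. By Dhar's burning test, $\eta$ is recurrent if and only if $3-\eta\in\Omega(H_L)$. By Cramer's rule,
$$g_L:=|\Omega(H'_L)|/|\Omega(H_L)|=G_{H_L}(o,o)\le C\log L.$$

A *wave* consists of toppling $o$ once and then stabilizing all other sites [IKP]. Let $W$ be the number of waves. If $W\ge1$, let $\xi_1$ be the restriction of $3-\eta$ to the sites other than $o$, and put $\xi_{k+1}=T\xi_k$. Comparing the toppling rule with the burning rule and (2.1), the $k$-th wave topples exactly $F(\xi_k)$.

Just before that wave, the height is 4 at $o$ and $3-\xi_k$ elsewhere. This configuration determines $\eta$, because adding a grain and stabilizing permutes the recurrent states. It also determines $k$, because $\Delta$ is invertible. Hence, for $h\ge0$,
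$$\mathbb E_{\nu_{B(o,L)}}\sum_{k=1}^Wh(\xi_k)\le g_L\,\mathbb E'h.\tag{2.2}$$

## 3. Spanning tree estimates

Put $\delta=10^{-4}$. Given $K$, call the circle of radius $\rho$ about $z$ *tame* if all its vertices are connected by forest edges within
$$A=\{\rho/K<|x-z|<K\rho\}.$$

**Lemma 3.1.** There is an integer $K\ge10$ with the following property. If $\rho\ge K$ and $H$ is regular on $A$, then the circle is tame with probability at least $1-\delta$, conditionally on all edges not meeting $A$.

*Proof.* Tameness is increasing, so we may wire the whole complement of $A$. We use Wilson's algorithm along nets, as in [S]. It suffices that every walk after the first hits the existing tree before the boundary.

Let $A_k=\{x:\bigl||x-z|-\rho\bigr|\le\rho/(2k)\}$. Let $\mathcal N_k$ be a $2^{-k}\rho$-net of $A_k$ with at most $C4^k$ points. Start walks from $\mathcal N_{k_0},\mathcal N_{k_0+1},\dots$ until the mesh is below 1.

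A walk from $\mathcal N_{k+1}$ travels distance at least $c\rho/k^2$ before leaving $A_k$. In each stretch of diameter $4\cdot2^{-k}\rho$ it has probability at least $c$ of making a circuit that meets the existing tree. So the probability that some walk after stage $k_0$ fails is at most $\sum_{k\ge k_0}C4^ke^{-c2^k/k^2}$. Fix $k_0$ so that this is below $\delta/2$.

The first walk creates a path from $A_1$ to the boundary. Any later walk in $A_1$ has probability at least $c$ of hitting this path before leaving $\{\rho/4<|x-z|<4\rho\}$. After leaving, it returns to $A_1$ before the boundary with probability at least $1-C/\log K$. Thus stage $k_0$ fails with probability at most $C4^{k_0}/\log K$, which is below $\delta/2$ for large $K$. ∎

Fix this $K$.

**Lemma 3.2.**

(a) Let $\rho\ge K$ and let $H$ be regular on $B(z,2K^4\rho)$. If the circles of radii $K\rho$, $2K\rho$, $2K^3\rho$ are tame, then some $y$ satisfies
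$$D(B(z,\rho))^+\subset D(y)\subset B(z,2K^3\rho).$$

(b) There is $\gamma\in(0,1]$ such that, if $1\le\rho\le\rho'$ and $H$ is regular on $B(z,\rho')$, then with probability at least $1-C(\rho/\rho')^\gamma$ some $y$ satisfies $B(z,\rho)\subset D(y)\subset B(z,\rho')$.

*Proof.* A descendant of $B(z,\rho)$ outside $B(z,K\rho)$ would give a forest path between two points of the first circle that enters $B(z,\rho)$. This contradicts tameness. The second circle forces the smallest subtree containing $B(z,2K\rho)$ to lie in $B(z,2K^2\rho)$. Let $y$ be its top vertex, and repeat the first argument with the third circle. This proves (a). For (b), apply (a) and Lemma 3.1 in order $\log(\rho'/\rho)$ disjoint annuli. ∎

Consequently, for $2\le\rho\le L$ and an edge $e$ inside $B(o,\rho/2)$,
$$g_L\,\mathbb P'\bigl(e\text{ joins the two trees, and the tree of }o\text{ leaves }B(o,\rho)\bigr)\le C\rho^{-\gamma}.\tag{3.1}$$
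Indeed, as in [BR], adding $e$ maps these forests injectively to spanning trees of $H_L$ in which the descendants of an endpoint of $e$ leave $B(o,\rho)$.

**Lemma 3.3.** Let $A=\{\rho_1\le|x|\le\rho_2\}$ and $A'=\{e^{-2b}\rho_1\le|x|\le e^{2b}\rho_2\}$, where $\rho_2\ge2\rho_1$, $b\ge4$ and $e^{-2b}\rho_1\ge10$. For any two networks regular on $A'$, the laws of the unoriented forest inside $A$ differ by at most $Cb^{-1}\log(\rho_2/\rho_1)$ in total variation.

*Proof.* Fix an edge $e=uv$ in $A$. Put $\psi=a(\cdot-v)-a(\cdot-u)$, which has energy $1/2$. Let $\chi(x)$ be 0 where $|\log(|x|/|u|)|\le b/2$, be 1 where this quantity is at least $b$, and be linear in $\log|x|$ in between. On the support of $\chi$ we have $|\psi|\le C/|u|$ and $|\nabla\psi|\le C/\max(|u|,|x|)^2$. Therefore
$$\mathcal E(\chi\psi)\le\varepsilon:=C/(b|u|^2).$$

The function $h=(1-\chi)\psi$ is supported inside $A'$. In any network regular on $A'$, Dirichlet's principle gives
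$$\mathbb P(e\text{ is present})\ge2(h(u)-h(v))-\mathcal E(h)=\tfrac12-\mathcal E(\chi\psi)\ge\tfrac12-\varepsilon.$$
Make the same construction on the dual lattice and rotate the gradient. This gives a divergence-free flow $j$ in $A'$ with $2j(e)-\|j\|_2^2\ge\frac12-\varepsilon$. The unit flow $\mathbf 1_e-j$ and Thomson's principle then give $\mathbb P(e\text{ is present})\le\frac12+\varepsilon$.

Both forests dominate the wired tree of $A'$, to which these estimates also apply. Couple monotonically and sum $2\varepsilon$ over $e$. ∎

## 4. Diodes

The *diode* is the following pattern of heights $\eta=3-\xi$ on a set $R$ of ten sites. The sites $p=(0,0)$ and $q=(3,0)$ are not in $R$.
$$\begin{matrix}\cdot&0&1&\cdot\\0&3&3&0\\p&3&2&q\\\cdot&0&1&\cdot\end{matrix}$$
Call the four central sites the *square* and the other six the *walls*. A site of height $k$ needs $4-k$ burnt neighbours. So any fire started outside $R$ obeys two rules.

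1. A wall cannot burn before all its non-wall neighbours have burnt. Once the square and the outside neighbours of $R$ have burnt, all walls can burn.
2. No site of the square can burn before $p$. Once $p$ has burnt, the whole square can burn.

Thus, seen from outside, $R$ acts as a single arc $p\to q$.

Let $X=11\mathbb Z^2$. For $x\in X$, let $f_x$ indicate a diode on $R_x=x+R$. If $H$ is regular on $B(x,4)$, let $H^x$ be obtained by deleting $R_x$ and adding the arc $x+p\to x+q$. By the two rules, restriction is a bijection
$$\{\xi\in\Omega(H):f_x=1\}\longrightarrow\Omega(H^x).\tag{4.1}$$
With two roots, it preserves $F(\xi)$ outside $R_x$.

**Lemma 4.1 (exact orthogonality).** If $x\ne y$ in $X$ and $H'_L$ is regular on $B(x,4)\cup B(y,4)$, then
$$\mathbb E'\bigl[(f_x\circ T-f_x)(f_y\circ T-f_y)\bigr]=0.$$

*Proof.* Condition on $f_x=1$. By (2.1), $T\xi$ agrees on $R_y$ with the result of applying the map $T$ of the network $H^x$. That map permutes $\Omega(H^x)$, so
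$$\mathbb E'[f_x\,(f_y\circ T)]=\mathbb E'[f_xf_y].$$
The same holds with $x$ and $y$ exchanged, and $T$ preserves $\mathbb P'$. Expand the product. ∎

### Determinants

We use a directed version of the method of [MD1]. Fix a tree directed away from $p$ that spans $R\cup\{p\}$. Let $Z_0$ consist of all arcs with an end in $R$, except the arcs of this tree and $(2,0)\to q$. Put $Z_x=x+Z_0$. Forests of $H^x$ correspond bijectively to forests of $H$ avoiding $Z_x$.

Deleting an arc $v\to u$ subtracts $\mathbf 1_u-\mathbf 1_v$ from row $u$ of $\Delta$. Define
$$Y(v\to u,\ v'\to u')=G(u,u')-G(v,u').$$
Then (4.1) and the matrix-tree theorem give, for $x\ne y$,
$$\mathbb Ef_x=\det(I-Y)_{Z_x},\qquad\mathbb Ef_xf_y=\det(I-Y)_{Z_x\cup Z_y}.\tag{4.2}$$
The entries of $Y$ are values of unit current flows, so $|Y|\le1$. The covariance is a fixed polynomial in these entries, and each monomial contains a factor from each off-diagonal block. In particular,
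$$|\operatorname{Cov}(f_x,f_y)|\le C\max_{Z_x\times Z_y}|Y|\,\max_{Z_y\times Z_x}|Y|.\tag{4.3}$$

**Lemma 4.2.** Let $H$ be regular on $B(x,\rho)$, with $\rho\ge100$.

(a) For any vertex $u'\notin B(x,\rho)$, the increments of $G(\cdot,u')$ on $B(x,\rho/4)$ are $O(1/\rho)$.

(b) The function $G(u,u')+a(u-u')$ has first differences $O(1/\rho)$ for $u,u'\in B(x,\rho/4)$. Its second differences, including mixed ones, are $O(\rho^{-2})$ for $u,u'\in B(x,\rho/5)$.

*Proof.* In either case let $h=G(\cdot,u')$. Let $\alpha,\beta$ be its minimum and maximum on the circle of radius $\lfloor\rho/2\rfloor$. We claim $\beta-\alpha\le C$. The truncation $\bar h$ of $h$ to $[\alpha,\beta]$ satisfies
$$\mathcal E(\bar h)\le\langle\nabla h,\nabla\bar h\rangle\le\beta-\alpha.$$

Suppose $\alpha<\beta$. By the maximum principle, $\{h\ge\beta\}$ connects the circle to $u'$, and $\{h\le\alpha\}$ connects it to a root. So each set meets at least $\rho/5$ rows or $\rho/5$ columns of $B(x,\rho)$.

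At least $\rho/5$ rows and columns must then have oscillation of $\bar h$ at least $(\beta-\alpha)/5$. Otherwise the two sets would be joined by at most three lines of smaller oscillation. Each line of large oscillation contributes energy at least $c(\beta-\alpha)^2/\rho$. Hence $\mathcal E(\bar h)\ge c(\beta-\alpha)^2$, proving the claim.

Now apply the gradient estimate to $h$ in case (a), and to $h+a(\cdot-u')$ in case (b). The function in (b) is symmetric and harmonic in each variable, so a second application bounds its second differences. ∎

Let
$$Y^\infty(v\to u,\ v'\to u')=a(v-u')-a(u-u').$$
For $z\in X$, let $\Gamma(z)$ be the value of $\operatorname{Cov}(f_0,f_z)$ obtained by using $Y^\infty$ in (4.2). Put
$$\sigma(\ell)=\sum_{z\in X,\ |z|\le\ell}\Gamma(z).$$
By (4.3),
$$|\Gamma(z)|\le C(1+|z|)^{-2},\qquad|\sigma(\ell)-\sigma(\ell')|\le C(1+|\log(\ell/\ell')|).\tag{4.4}$$
If $H$ is regular on $B(x,\rho)$ and $|y-x|\le\rho/5$, then $Y=Y^\infty+O(1/\rho)$ on $Z_x\cup Z_y$. The polynomial structure of the covariance gives
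$$\operatorname{Cov}(f_x,f_y)=\Gamma(y-x)+O\Bigl(\frac1{\rho(1+|x-y|)}\Bigr).\tag{4.5}$$

### The diode detects direction

For $h\in\mathbb R^2$, let $Y^h$ be $Y^\infty$ with $\langle h,u-v\rangle$ added to every entry of the row $v\to u$. This is a rank-one perturbation, so
$$\det(I-Y^h)_{Z_0}=\pi_0+\langle\theta,h\rangle\tag{4.6}$$
for a number $\pi_0$ and a vector $\theta\in\mathbb R^2$.

**Lemma 4.3.** $\theta\ne0$.

*Proof.* The reflection $x_1\mapsto3-x_1$ preserves $R$ and turns the diode into a pattern acting as $q\to p$. Suppose $\theta=0$. In a network regular on $B(o,\rho)$, Lemma 4.2(b) gives $Y=Y^h+O(\rho^{-2})$ near $R$, for some $h=O(1/\rho)$. So the diode and its mirror image both have probability $\pi_0+O(\rho^{-2})$. We exhibit a network that contradicts this.

Take the rectangle $\{|x_1-\frac32|\le3\rho,\ |x_2|\le3\rho\}$ with free boundary and a single root $z$, where $z_1>\rho$. Let $H^0$ be this network with $R$ deleted, and $G^0$ its Green function. Let $\lambda$ be the number of spanning trees of $H^0$ divided by that of the rectangle. We have $\lambda\ge c$, since a spanning tree of the rectangle can be converted into one of $H^0$ by changing only edges near $R$.

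By (4.1), the diode has probability $\lambda(1+G^0(q,q)-G^0(p,q))$. So the two probabilities differ by $\lambda(G^0(q,q)-G^0(p,p))$.

Let $\psi$ be the potential of the unit current from $q$ to $p$ in $H^0$, normalized to be odd under the reflection. It does not depend on $z$. We have $G^0(\cdot,q)-G^0(\cdot,p)=\psi-\psi(z)$. Adding the values at $p$ and $q$ gives
$$G^0(q,q)-G^0(p,p)=-2\psi(z).$$

On the right half, $\psi$ dominates the Green function with pole $q$ of the walk killed on the column $x_1=2$. By gambler's ruin, this walk reaches $x_1=2\rho$ with probability at least $c/\rho$. It then spends expected time at least $c\rho^2$ in $\{x_1>\rho\}$. Hence some $z$ with $z_1>\rho$ has $\psi(z)\ge c/\rho$, a contradiction for large $\rho$. ∎

## 5. Pockets

Fix an odd integer $M\ge30K^4$. Let $m$ be large and put $n=m^2$.

The *cells of level $j$* are the squares of side $\ell_j=11M^j$ centred on $\ell_j\mathbb Z^2$. For $j\ge1$, a cell $Q$ of level $j$ consists of $M\times M$ cells of level $j-1$. Its *centre* $Q^\circ$ is the middle one. Its *core* $B_Q$ is the middle $13\times13$ array. Write $\ell_Q$ for the side of $Q$, and put
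$$|Q|_X=|Q\cap X|,\qquad S_Q=\sum_{x\in Q\cap X}f_x.$$

If $H$ is regular within distance $5\ell_Q$ of $Q$, then
$$\operatorname{Var}S_Q=|Q|_X\bigl(\sigma(\ell_Q)+O(1)\bigr).\tag{5.1}$$
Indeed, by (4.4) and (4.5), a point at distance $d$ from $Q^c$ contributes $\sigma(\ell_Q)+O(\log(2\ell_Q/d))$, and this error has bounded average.

We now fix the order on arcs. Give $v\in\mathbb Z^2$ the rank
$$\sum_{j=1}^{3n}2^j\,\mathbf 1\{v\text{ is in the core of its level-}j\text{ cell}\}.$$
Order arcs by the ranks of their heads, breaking ties in a fixed way. For every cell $Q$ of level between 1 and $3n$,
$$\text{arcs with head in }Q\setminus B_Q\text{ precede arcs with head in }B_Q.\tag{5.2}$$

Below, all cells have levels between 2 and $3n$, the network is regular on them, and $\Phi$ stands for any one of our explorations.

Call $Q$ *good* for a forest if some $y$ satisfies
$$D(B_Q)^+\subset D(y),\qquad D(y)^+\subset Q.$$
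Its *pocket* is then $U_Q=D(B_Q)$. Goodness and the pocket depend only on the arcs inside $Q$.

Suppose $Q_1,\dots,Q_i$ are cells, each contained in the centre of the preceding one. The annuli $Q_j\setminus B_{Q_j}$ are disjoint, so Lemmas 3.1 and 3.2(a) give
$$\mathbb P(\text{none of }Q_1,\dots,Q_i\text{ is good})\le(3\delta)^i\le16^{-i}.\tag{5.3}$$

For a pocket $U=U_Q$, let $H_U$ consist of the lattice edges inside $U$, together with the edges from $B_Q$ to $U^c$, whose outer ends are wired to a root. The forest arcs with heads in $U$ form a forest of $H_U$. *Resampling $U$* means replacing them by a uniform forest of $H_U$. Let $n_U(v)$ be the number of neighbours of $v$ outside $U$ if $v\in U\setminus B_Q$, and 0 if $v\in B_Q$.

Parts (a) and (b) of the next lemma adapt the two-phase burning of [JW, GJ].

**Lemma 5.1.** Let $Q$ be good for $\tau=\Phi\xi$, with pocket $U$.

(a) $U$ is the set left unburnt when the fire is forbidden to enter $B_Q$.

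(b) Resampling $U$ keeps $Q$ good with the same pocket, and leaves $\xi$ unchanged off $U$. On $U$, the configuration $\xi-n_U$ corresponds to $\tau|_U$ under the exploration of $H_U$.

(c) Resampling $U$ does not affect the goodness or the pocket of a cell not contained in $Q$. If $Q'\subsetneq Q$ is good, then $U_{Q'}^+$ is either contained in $U$ or disjoint from $U$. In the second case, $Q'$ remains good with the same pocket.

*Proof.* Put $P=D(y)$. Consider the first time an arc with head in $B_Q$ is tested. Its tail lies in $P$, so $y$ is burnt. By (5.2), no arc from $P$ into $Q\setminus B_Q$ is available. Hence all of $P\setminus U$ is burnt, none of $U$ is burnt, and all arcs from $U^c$ to $U\setminus B_Q$ have been tested.

It follows that no arc from $U$ to $U^c$ is ever tested. So the tests of arcs with heads outside $U$ do not depend on the forest in $U$. The remaining tests of arcs with heads in $U$ form the exploration of $H_U$. Inserting any other forest of $H_U$ leaves $U$ and $P$ unchanged, so the same description applies to it. This proves (b). It also shows that $U^c$ burns without $U$ and that $\xi\ge n_U$ on $U$, which gives (a).

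If a set contains $P$ or is disjoint from $P$, resampling does not change its descendants. For $Q'\not\subset Q$, this applies to $B_{Q'}$ and to any witness $y'$ of goodness, since such a witness lies outside $P$. This proves the first assertion of (c).

A cell $Q'\subsetneq Q$ is contained in $B_Q$ or disjoint from it. If $Q'$ is good with witness $y'$, it follows that $D(y')$ is contained in $U$ or disjoint from $U$. In the second case, $D(y')$ is not adjacent to $B_Q$. So no arc with tail in $D(y')$ changes. ∎

**Lemma 5.2.** Let $Q$ be good, and let $\ell$ be the side of $Q^\circ$. Under resampling of $U=U_Q$,
$$\operatorname{Var}S_{Q^\circ}=|Q^\circ|_X\bigl(\sigma(\ell)+O(1)\bigr),$$
$$\operatorname{Cov}(S_Q,S_{Q^\circ})=|Q^\circ|_X\bigl(\sigma(\ell)+O(\sqrt{\log\ell})\bigr).$$

*Proof.* Fix $x\in Q^\circ\cap X$. On $B(x,5\ell)$, the network $H_U$ is regular and $n_U=0$. So (5.1) gives the first claim, and (4.5) gives
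$$\sum_{|y-x|\le\ell}\operatorname{Cov}(f_x,f_y)=\sigma(\ell)+O(1).$$

Now let $|y-x|>\ell$, and assume that $f_y$ is not constant under resampling. We claim that (4.2) holds in $H_U$, with $Z_y$ replaced by some set $Z'_y$ of arcs having an end in $R_y$. If $y\in B_Q$, take $Z'_y=Z_y$. Otherwise $R_y$ and its neighbours avoid $B_Q$. Burning $\xi-n_U$ in $H_U$ continues a fire that has burnt $U^c$, so the two diode rules still apply. There are two cases.

- If $y+p\in U$, the rules and Lemma 5.1(a) give $R_y\subset U$. The pattern acts as the arc $y+p\to y+q$, or has no effect on $U\setminus R_y$ if $y+q\notin U$. Let $Z'_y$ be the set of arcs of $Z_y$ that belong to $H_U$.
- If $y+p\notin U$, then $R_y\cap U$ consists of walls, which act as deleted vertices. Keep one incoming arc at each of them, taken from a fixed forest of $H_U$. Let $Z'_y$ be all other arcs of $H_U$ with an end in $R_y$.

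In each case, configurations with $f_y=1$ are equinumerous with forests avoiding $Z'_y$. This remains true when we also impose $f_x=1$ and avoidance of $Z_x$. The claim follows.

By Lemma 4.2(a), $Y=O(1/\ell)$ on $Z_x\times Z'_y$. Put $\varepsilon_y=\max_{Z'_y\times Z_x}|Y|$. These entries are gradients of the functions $G(\cdot,u)$ with $|u-x|\le4$, whose energies are $G(u,u)$. Therefore
$$\sum_y\varepsilon_y^2\le C\max_{|u-x|\le4}G(u,u)\le C\log\ell.$$
The last bound holds because $H_U$ contains the full square $B_Q$ and an edge from it to the root. There are $O(\ell^2)$ sites $y$. By (4.3) and Cauchy–Schwarz, their total contribution is $O(\sqrt{\log\ell})$. ∎

### The noise carried by pockets

Let $\mathcal D(Q)$ be the family of subcells of $Q$ in the top $m$ levels, including $Q$. By Lemma 5.1(c), the pockets of its good members are nested or separated, and resampling a maximal pocket preserves the family of maximal pockets.

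Call two forests *$Q$-equivalent* if they differ only by resampling these maximal pockets. Let $E_Q$ denote averaging over the $Q$-class. Define
$$N_Q=S_Q-E_QS_Q,\qquad v_Q=E_QN_Q^2.$$
Only diodes meeting a pocket contribute to $N_Q$. By Lemma 2.1, $N_Q$ and $v_Q$ are functions of the forest arcs inside $Q$, and are the same functions for every exploration.

Call $x\in Q\cap X$ *covered* if it lies in the centre of a good member of $\mathcal D(Q)$. Let $c_Q$ be the number of covered points.

**Lemma 5.3.** We have $\mathbb Ec_Q\ge(1-e^{-cm})|Q|_X$ and
$$v_Q\ge\bigl(\sigma(\ell_Q)-Cm-C\sqrt{\log\ell_Q}\bigr)E_Qc_Q.$$

*Proof.* For a uniform $x\in Q\cap X$, the events that $x$ lies in the centre of its cell at the $m$ levels are independent, each of probability $M^{-2}$. By (5.3), $x$ is uncovered with probability at most $(1-\frac12M^{-2})^m$.

Let $\mathcal C$ be the set of good members of $\mathcal D(Q)$ whose centres are maximal under inclusion. These centres partition the covered points. For $Q'\in\mathcal C$, let $V_{Q'}$ be $S_{Q'^\circ}$ minus its mean under resampling of $U_{Q'}$. For $Q'\notin\mathcal C$, put $V_{Q'}=0$.

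Resampling $U_{Q'}$ preserves the $Q$-class and the event $Q'\in\mathcal C$. Hence $E_QV_{Q'}=0$.

Suppose $Q',Q''\in\mathcal C$ are distinct, and $Q''$ is not the larger. Then $Q''$ is disjoint from $Q'^\circ$. So resampling $U_{Q''}$ preserves $S_{Q'^\circ}$, the pocket $U_{Q'}$, and the membership of both cells in $\mathcal C$. Thus it preserves $V_{Q'}$, and $E_Q[V_{Q'}V_{Q''}]=0$.

With $V=\sum V_{Q'}$, we obtain
$$v_Q\ge2E_Q[S_QV]-E_Q[V^2]=E_Q\sum_{Q'\in\mathcal C}\Bigl(2\operatorname{Cov}(S_{Q'},S_{Q'^\circ})-\operatorname{Var}S_{Q'^\circ}\Bigr).$$
Each summand is computed under resampling of $U_{Q'}$. Apply Lemma 5.2 and (4.4). ∎

## 6. An almost conserved statistic

Let $w=\kappa m$, where the large integer $\kappa$ will be fixed in Section 7. In this section constants do not depend on $\kappa$ or $m$.

*Shell $k$* is the level-$(k+1)$ cell at $o$ minus the level-$k$ cell at $o$. Its *tiles* are the cells of level $k-m$ that it contains. A *block* is a union of $w$ consecutive shells with indices in $[n,2n]$.

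Fix a block. For a tile $Q$ with midpoint $z_Q$, put $\varphi_Q=\langle\theta,z_Q\rangle/\|z_Q\|^2$. Since $\theta\ne0$, summing over the tiles of the block gives
$$\sum_Q\varphi_Q^2|Q|_X\asymp w.\tag{6.1}$$
Define
$$\widetilde N_Q=N_Q\mathbf 1\{v_Q\le n^2|Q|_X\},\qquad S=\sum_Q\varphi_QS_Q,$$
$$\Psi(\xi)=S(\xi)-\sum_Q\varphi_Q\widetilde N_Q(\Phi\xi).$$
On $H'_L$ we take $\Phi=\Phi_s$. Note that $E_Q\widetilde N_Q=0$, while $S_{Q'}$ and $\widetilde N_{Q'}$ are constant on $Q$-classes for tiles $Q'\ne Q$.

**Proposition 6.1 (conservation).** If $B(o,L)$ contains the block, then
$$\mathbb E'(\Psi\circ T-\Psi)^2\le Cwn^2e^{-cm}.$$

*Proof.* Since $\Phi_sT=\Phi_o$,
$$\Psi(T\xi)-\Psi(\xi)=S(T\xi)-S(\xi)-\sum_Q\varphi_Q\bigl(\widetilde N_Q(\Phi_o\xi)-\widetilde N_Q(\Phi_s\xi)\bigr).\tag{6.2}$$

If $x$ is covered in $\Phi_o\xi$, then $R_x$ and its neighbours lie in one tree. By (2.1), $f_x(T\xi)=f_x(\xi)$ in that case. Lemmas 4.1 and 5.3 therefore give
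$$\mathbb E'(S\circ T-S)^2\le Cwe^{-cm}.$$

Let $t_Q=0$ if $\Phi_o\xi$ and $\Phi_s\xi$ have the same arcs inside $Q$, and $t_Q=1$ otherwise. Only tiles with $t_Q=1$ contribute to the sum in (6.2).

*Such tiles are rare.* Let $Q$ be a tile of shell $k$. Suppose that $i$ of the cells of levels $k-m+1,\dots,k$ contain $Q$ in their centre. If one of these cells is good for both forests, then its two pockets coincide by Lemma 5.1(a). The forests agree on that pocket by Lemma 5.1(b), so $t_Q=0$.

Otherwise, at least $i/2$ of these cells fail to be good for one of the two forests. Each forest is uniform, so by (5.3) this has probability at most $2\cdot2^i16^{-i/2}=2^{1-i}$. For a uniform tile of the shell, $i$ is binomial with parameters $m$ and $M^{-2}$. Since $|\varphi_Q|\le C/\ell_k$ in shell $k$, we get
$$\sum_Q\varphi_Q^2|Q|_X\,\mathbb E't_Q\le Cwe^{-cm}.\tag{6.3}$$

*Their contributions are orthogonal.* Fix either one of the two explorations, and use it to define $\widetilde N_Q$ and the $Q$-classes. If $t_Q=0$, both forests have the same maximal pockets in $Q$. Make the same replacement in these pockets in both forests. By Lemma 5.1(b), the results are $\Phi_o\xi'$ and $\Phi_s\xi'$ for a single configuration $\xi'$. The symmetric difference of the forests is unchanged.

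It follows that $t_Q$ and $(1-t_Q)t_{Q'}$ are constant on $Q$-classes. For $Q\ne Q'$, write
$$t_Qt_{Q'}=t_{Q'}-(1-t_Q)t_{Q'}.$$
Multiply by $\widetilde N_Q\widetilde N_{Q'}$. The first term averages to zero on $Q'$-classes, and the second on $Q$-classes. Hence
$$\mathbb E'\Bigl(\sum_Q\varphi_Qt_Q\widetilde N_Q\Bigr)^2=\sum_Q\varphi_Q^2\,\mathbb E'\bigl[t_QE_Q\widetilde N_Q^2\bigr]\le n^2\sum_Q\varphi_Q^2|Q|_X\,\mathbb E't_Q.$$
Apply (6.3) for each of the two explorations. ∎

Next we compare the two possible positions of the root. Let $H^s=H_{L'}$. Let $H^o$ be $B(o,L')$ with free boundary and root $o$. Write $\mu^s,\mu^o$ for the means of $\Psi$ in these networks.

**Proposition 6.2 (separation).** There is $c_*>0$ such that, for large $m$ and all sufficiently large $L'$,
$$\mu^o-\mu^s\ge c_*w,\qquad\operatorname{Var}\Psi\le Cwm\quad\text{in both networks}.$$

*Proof.* As $L'\to\infty$, the kernel $Y$ of $H^s$ tends to $Y^\infty$, by Lemma 4.2(b). The Green function of $H^o$ tends to that of $\mathbb Z^2$ killed at $o$, which is $a(u)+a(u')-a(u-u')$. Its kernel therefore tends to $Y^\infty$ with $a(u)-a(v)$ added to the row $v\to u$. Only finitely many entries matter, so it suffices to estimate the moments of $S$ with these limits.

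By (4.6), the two means of $f_x$ differ by
$$\frac{\langle\theta,x\rangle}{2\pi\|x\|^2}+O(|x|^{-2}).$$
Since $\mathbb E\widetilde N_Q=0$, the two means of $\Psi$ differ by $\frac1{2\pi}\sum_Q\varphi_Q^2|Q|_X+O(wM^{-m})$. The first claim follows from (6.1).

In both networks,
$$|\operatorname{Cov}(f_x,f_y)|\le C|x-y|^{-2}\qquad(x\ne y).\tag{6.4}$$
To see this, assume $|x|\le|y|$. For $H^s$, and for $H^o$ when $|y|\le2|x|$, both factors in (4.3) are $O(1/|x-y|)$. For $H^o$ with $|y|>2|x|$, they are $O(1/|x|)$ and $O(|x|/|y|^2)$.

Let $x$ lie in a tile $Q$, at distance $d$ from $Q^c$. By (6.4), the pairs $(x,y)$ with $y\notin Q$ and $|y|\ge|x|$ contribute at most $C|x|^{-2}\log(2|x|/d)$ to $\operatorname{Var}S$. The logarithm has average $O(m)$ over the tile. Together with (5.1), this gives
$$\operatorname{Var}S\le\sum_Q\varphi_Q^2|Q|_X\,\sigma(\ell_Q)+Cwm.\tag{6.5}$$

Let $I_Q=\mathbf 1\{v_Q\le n^2|Q|_X\}$. Averaging over classes gives
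$$\operatorname{Var}\Psi=\operatorname{Var}S-\sum_Q\varphi_Q^2\,\mathbb E[v_QI_Q].\tag{6.6}$$
We have $\log\ell_Q\le Cn=Cm^2$, and hence $|\sigma(\ell_Q)|\le Cn$. Thus $\mathbb Ev_Q\le\operatorname{Var}S_Q\le Cn|Q|_X$, and $\mathbb P(I_Q=0)\le C/n$. By Lemma 5.3,
$$\mathbb E[v_QI_Q]\ge(\sigma(\ell_Q)-Cm)\,\mathbb E[c_QI_Q]\ge|Q|_X(\sigma(\ell_Q)-C'm),$$
because $\mathbb E[c_QI_Q]=|Q|_X(1-O(1/n))$. Substitute this and (6.5) into (6.6). The terms involving $\sigma$ cancel, leaving $O(wm)$. ∎

## 7. Proof of the main results

### Typical blocks

Given a block, choose integers $\rho_1,\rho_2$ comparable to its inner and outer radii, with $K^2$ dividing $\rho_1$. Require that $\{\rho_1\le|x|\le\rho_2\}$ contains the block and its neighbours. Put
$$A=\{\rho_1/K^3\le|x|\le K^3\rho_2\},$$
and let $\omega$ be the unoriented forest inside $A$.

Let $\mathcal T$ be the event that the circles of radii $\rho_1/K^2$, $\rho_1$, $\rho_2$, $K^2\rho_2$ are tame, and that $\omega$ connects all points of $\{\rho_1/K^2\le|x|\le K^2\rho_2\}$. In $H^s$ and $H^o$, tameness implies this connectivity. So $\mathcal T$ has probability at least $1-4\delta$ there.

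On $\mathcal T$, the value of $\Psi$ is determined by $\omega$ and by the root to which the block is attached. Indeed, let $P$ be the smallest subtree containing $\{\rho_1\le|x|\le\rho_2\}$. By tameness, it is disjoint from the subtrees spanning the outermost and innermost circles. If the root is $s$, the top vertex of $P$ is the point where the unique path to the outer subtree leaves $P$. If the root is $o$, use the inner subtree. The oriented tree $P$ then determines $\Psi$, by Lemma 2.1.

Call these two values $\Psi^s(\omega)$ and $\Psi^o(\omega)$. Say that the block is *typical* if $\mathcal T$ holds and
$$|\Psi^s(\omega)-\mu^s|\le c_*w/4,\qquad|\Psi^o(\omega)-\mu^o|\le c_*w/4.$$

Apply Lemma 3.3 to $A$, with $b$ a large constant multiple of $w$, so that its bound is at most $\delta$. Let $A'$ be the enlarged annulus. We can choose $J\ge cm/\kappa$ blocks whose enlarged annuli are disjoint and lie in shells $n,\dots,2n$. Put
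$$\rho_-=\ell_{n-1},\qquad\rho_+=\ell_{2n+1},\qquad r_m=\lceil\rho_+^{3/\gamma}\rceil,\qquad L=r_m^3.$$
All the enlarged annuli lie in $B(o,\rho_+)\setminus B(o,\rho_-)$.

In $H'_L$, condition on all edges not meeting the annulus $A'$ of a chosen block. Compare the conditional law with $H^s$ and $H^o$ using Lemma 3.3. By Proposition 6.2 and Chebyshev's inequality, the block is atypical with conditional probability at most $2(5\delta+C/\kappa)$. Fix $\kappa$ so that this is at most $1/100$. Then
$$\mathbb P'(\text{at least }J/2\text{ blocks are atypical})\le2^J100^{-J/2}=5^{-J}.\tag{7.1}$$
From now on constants may depend on $\kappa$. Write $\Psi_1,\dots,\Psi_J$ for the statistics of the chosen blocks.

### The avalanche in $B(o,L)$

For an avalanche with $W\ge1$, consider the forests
$$\tau_0=\Phi_s\xi_1,\qquad\tau_k=\Phi_o\xi_k=\Phi_s\xi_{k+1}\quad(1\le k\le W).$$
The tree of $o$ in $\tau_k$ is the $k$-th wave. In $\tau_0$, some neighbour of $o$ belongs to the tree of $s$, because $\eta$ is recurrent. We bound four exceptional events using (2.2).

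1. The tree of $o$ in $\tau_0$ leaves $B(o,\rho_-)$. By (3.1), applied to the edges at $o$, this has probability at most $C\rho_-^{-\gamma}$.
2. Some wave leaves $B(o,r_m)$ without containing $B(o,\rho_+)$. By (3.1), summed over the edges of $B(o,\rho_+)$, this has probability at most $C\rho_+^2r_m^{-\gamma}\le C/\rho_+$.
3. Some $\tau_k$ with $0\le k\le W$ has at least $J/2$ atypical blocks. By (7.1), this has probability at most $2g_L5^{-J}$.
4. The total variation $\sum_{k=1}^W\sum_{j=1}^J|\Psi_j(\xi_{k+1})-\Psi_j(\xi_k)|$ is at least 1. By Proposition 6.1 and Markov's inequality, this has probability at most $Cg_LJ(wn^2e^{-cm})^{1/2}$.

Since $g_L\le Cm^2$, the total probability is at most $Ce^{-cm}$.

Suppose none of these events occurs and $\mathrm{Rad}>r_m$. Some wave, say the $k$-th, leaves $B(o,r_m)$. All blocks are then attached to $o$ in $\tau_k$, and to $s$ in $\tau_0$. Some block $j$ is typical for both forests. For this block,
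$$\Psi_j(\xi_{k+1})-\Psi_j(\xi_1)\ge c_*w/2>1.$$
This contradicts the failure of event 4. We conclude that
$$\nu_{B(o,L)}(\mathrm{Rad}>r_m)\le Ce^{-cm}.\tag{7.2}$$

### Larger domains

Let $\Lambda\supset B(o,L)$ be finite. We compare the two sandpile measures by a coupling, in the spirit of [GJ].

The wired tree of $\Lambda$ dominates that of $B(o,L)$. By Kirchhoff's formula and Lemma 4.2(b), each edge in $B(o,r_m^2)$ has probability $\frac12+O(L^{-2})$ in both trees. So the trees can be coupled to agree there with probability $1-O(r_m^{-2})$.

By Lemma 3.2(b), with probability $1-O(r_m^{-\gamma})$ some $y$ satisfies
$$B(o,r_m+2)\subset D(y)\subset B(o,r_m^2-1).$$
When both events hold, the two trees contain the same oriented subtree on $D(y)$. By Lemma 2.1, the sandpiles then agree on $B(o,r_m+1)$. These heights determine whether $\mathrm{Rad}>r_m$. Hence (7.2) holds for $\nu_\Lambda$, and for $\nu$ by weak convergence.

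Given large $r$, take the largest $m$ with $r_m^3\le r$. Since $\log r_m\asymp m^2$, we have $m\asymp\sqrt{\log r}$. This proves Theorem 1. ∎

### Proof of Corollary 2

Each toppling increases the sum of the squared Euclidean distances of the grains from $o$ by 4. An avalanche with $\mathrm{Rad}\le r$ moves $O(r^2)$ grains, all within $B(o,r+1)$. Hence $\mathrm{Top}\le Cr^4$. Theorem 1 with $r=t^{1/8}$ gives the bound under $\nu$.

In $[-L,L]^2$, the same argument gives $\mathrm{Top}\le CL^4$, so we may assume $t\le CL^4$. A uniform site lies within distance $t^{1/8}$ of the boundary with probability $O(t^{-1/8})$. At every other site, Theorem 1 applies with $r=t^{1/8}$.

Finally, sand is lost only if the addition site is within distance $\sqrt L+1$ of the boundary, or the avalanche has radius greater than $\sqrt L$. The first event has probability $O(L^{-1/2})$, and Theorem 1 bounds the second. ∎

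## References

[AJ] S. Athreya, A. A. Járai, Infinite volume limit for the stationary distribution of Abelian sandpile models, *Comm. Math. Phys.* 249 (2004).

[BHJ] S. Bhupatiraju, J. Hanson, A. A. Járai, Inequalities for critical exponents in $d$-dimensional sandpiles, *Electron. J. Probab.* 22 (2017).

[BLPS] I. Benjamini, R. Lyons, Y. Peres, O. Schramm, Uniform spanning forests, *Ann. Probab.* 29 (2001).

[BR] A. Bou-Rabee, Sandpile avalanches in two dimensions are finite, arXiv:2610.13940.

[BTW] P. Bak, C. Tang, K. Wiesenfeld, Self-organized criticality: an explanation of the $1/f$ noise, *Phys. Rev. Lett.* 59 (1987).

[CL] R. Cori, Y. Le Borgne, The sand-pile model and Tutte polynomials, *Adv. Appl. Math.* 30 (2003).

[CP] D. Chebikin, P. Pylyavskyy, A family of bijections between $G$-parking functions and spanning trees, *J. Combin. Theory A* 110 (2005).

[D] D. Dhar, Self-organized critical state of sandpile automaton models, *Phys. Rev. Lett.* 64 (1990).

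[GJ] S. Gamlin, A. A. Járai, Anchored burning bijections on finite and infinite graphs, *Electron. J. Probab.* 19 (2014).

[H] T. Hutchcroft, Universality of high-dimensional spanning forests and sandpiles, *Probab. Theory Related Fields* 176 (2020).

[IKP] E. Ivashkevich, D. Ktitarev, V. Priezzhev, Waves of topplings in an Abelian sandpile, *Physica A* 209 (1994).

[J] A. A. Járai, Abelian sandpiles: an overview and results on certain transitive graphs, arXiv:1106.5358.

[JR] A. A. Járai, F. Redig, Infinite volume limit of the Abelian sandpile model in dimensions $d\ge3$, *Probab. Theory Related Fields* 141 (2008).

[JW] A. A. Járai, N. Werning, Minimal configurations and sandpile measures, *J. Theoret. Probab.* 27 (2014).

[LL] G. Lawler, V. Limic, *Random Walk: A Modern Introduction*, Cambridge, 2010.

[LP] R. Lyons, Y. Peres, *Probability on Trees and Networks*, Cambridge, 2016.

[MD1] S. Majumdar, D. Dhar, Height correlations in the Abelian sandpile model, *J. Phys. A* 24 (1991).

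[MD2] S. Majumdar, D. Dhar, Equivalence between the Abelian sandpile model and the $q\to0$ limit of the Potts model, *Physica A* 185 (1992).

[PKI] V. Priezzhev, D. Ktitarev, E. Ivashkevich, Formation of avalanches and critical exponents in an Abelian sandpile model, *Phys. Rev. Lett.* 76 (1996).

[S] O. Schramm, Scaling limits of loop-erased random walks and uniform spanning trees, *Israel J. Math.* 118 (2000).
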